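\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bW}{\mathbf W}
\newcommand{\Ua}{U^{\mathrm{ap}}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}

\title[Shock formation near the Couette flow]{Shock formation and sharp lifespan near the Couette flow in a 2D isentropic compressible fluid}
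\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the nonlinear evolution of small perturbations of the Couette flow for the 2D isentropic Euler equations on $\T\times\R$, at any positive Mach number. For every smooth, compactly supported profile that depends on the streamwise variable, the perturbation of size $\eps$ forms a shock at time $(\tau_*+o(1))\eps^{-2/5}$. The constant $\tau_*$ is computed from the linearized problem. No symmetry, compression or nondegeneracy condition is imposed. Up to the singularity the density, velocity and vorticity perturbations are $O(\eps^{4/5})$, while the gradient blows up like the inverse of the remaining time.

Before the shock, the acoustic part grows like $\eps t^{1/2}$ and is described by two Burgers equations, and the solenoidal velocity undergoes inviscid damping at the linear rates. In particular, the asymptotic stability of the incompressible Couette flow fails at every positive Mach number, even for divergence-free Gevrey data.
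\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the isentropic Euler equations
\begin{equation}\label{euler}
\pa_t\tilde\rho+\dv(\tilde\rho u)=0,\qquad \pa_tu+u\cdot\nabla u+\frac{\nabla P(\tilde\rho)}{M^2\tilde\rho}=0,\qquad (x,y)\in\T\times\R,
\end{equation}
where $\T=\R/2\pi\mathbb Z$ and $M>0$ is the Mach number. The pressure law is smooth, with $P'>0$ and $P'(1)=1$. We assume genuine nonlinearity,
\[
\kappa:=1+\tfrac12P''(1)\neq0,
\]
which holds for all polytropic and isothermal gases. We perturb the Couette flow by setting
\begin{equation}\label{data}
\tilde\rho=1+\rho,\qquad u=(y,0)+v,\qquad (\rho,v)|_{t=0}=\eps U^{in},\qquad U^{in}\in C_c^\infty(\T\times\R;\R^3).
\end{equation}
We write $\omega=\pa_xv^y-\pa_yv^x$, and $T_\eps\in(0,\infty]$ for the lifespan of the smooth solution.

For an incompressible fluid, Bedrossian and Masmoudi \cite{BM} proved that small Gevrey perturbations of the Couette flow converge to a nearby shear flow. The mechanism is \emph{inviscid damping}: the shear mixes the vorticity, and the velocity decays as a result. See \cite{IJ} for the case of a channel.

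In a compressible fluid the shear also amplifies sound. This was predicted in \cite{GLB,CTBM} and proved by Antonelli, Dolce and Marcati \cite{ADM}. For the linearized equations they showed that the density and the irrotational velocity generically grow like $t^{1/2}$, while the two components of the solenoidal velocity decay like $t^{-1/2}$ and $t^{-3/2}$. The linear theory has since been extended to non-isentropic fluids \cite{Zhai}, to viscous fluids in three dimensions \cite{ZZZ} and to monotone shear flows \cite{LZZ}. Nonlinear stability is known for viscous fluids when the perturbation is smaller than a power of the viscosity \cite{HLX,LWZ,LWXZ}. These results say nothing at zero viscosity, and we know of no earlier theorem on the outcome of the linear instability for \eqref{euler}.

The astrophysical literature does offer a prediction. In the rotating shearing sheet, Goodman and Rafikov \cite{GR} formally reduced the wake of a planet to a Burgers equation, and found that it breaks at a distance proportional to the power $-2/5$ of its amplitude. Heinemann and Papaloizou \cite{HP} gave a formal Burgers description of shearing waves. The heuristic behind our exponent is theirs.

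The mathematical theory of multidimensional shock formation deals mainly with perturbations of constant states or of simple waves. Sideris \cite{Sid} proved breakdown by an integral argument. John \cite{John87} and H\"ormander \cite{Hor} bounded the lifespan of small solutions of quasilinear wave equations from below in terms of a radiation field. Alinhac \cite{Al99} obtained matching upper bounds under a nondegeneracy condition. The geometry of the singularity was described by Christodoulou \cite{Chr}, see also \cite{CM}, and in the presence of vorticity in \cite{LS,BSV,SV}. The result closest in form to ours is that of Klainerman, Wang, Yang and Yu \cite{KWYY}: small, compactly supported, irrotational perturbations of a constant state in $\R^3$ form a shock at the time predicted by John and H\"ormander. These theories do not cover \eqref{data}. Here the background has vorticity of order one, so standard energy estimates lose a factor $e^{Ct}$, on a time interval whose length tends to infinity.

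\subsection{Statement of the results}
Let $\jap t=(1+t^2)^{1/2}$ and
\[
g(t)=\int_0^t\jap s\,ds,\qquad \theta_\pm=x-ty\pm g(t)/M,\qquad r_\pm=y\mp t/M .
\]
We show in Section \ref{sec:lin} that the solution of the \emph{linearized} equations with datum $U^{in}$ satisfies
\begin{equation}\label{rad}
\tfrac12(\rho\pm Mv^y)=\jap t^{1/2}F_\pm(\theta_\pm,r_\pm)+O_{L^2}(1)
\end{equation}
for unique functions $F_\pm(\theta,r)\in H^\infty(\T\times\R)$, which have zero mean in $\theta$. We call them the \emph{radiation fields} of $U^{in}$, and we set
\begin{equation}\label{taustar}
\tau_\pm=\Big(\frac{2}{5M}\max\big(\pm\kappa\,\pa_\theta F_\pm\big)\Big)^{-2/5}\in(0,\infty],\qquad \tau_*=\min\{\tau_+,\tau_-\}.
\end{equation}

\begin{theorem}\label{main}
Let $M>0$ and let $U^{in}\in C_c^\infty(\T\times\R)$ satisfy $\pa_xU^{in}\not\equiv0$. Then $\tau_*<\infty$ and
\begin{equation}\label{life}
\lim_{\eps\to0^+}\eps^{2/5}T_\eps=\tau_* .
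\end{equation}
The singularity at time $T_\eps$ is a shock. More precisely, there is a constant $C$ such that for all small $\eps>0$:
\begin{enumerate}
\item[(i)] $\norm{(\rho,v,\omega)(t)}_{L^\infty}\le C\eps^{4/5}$ for all $t<T_\eps$;
\item[(ii)] $C^{-1}\le(T_\eps-t)\norm{\nabla(\rho,v)(t)}_{L^\infty}\le C$ for $t$ close to $T_\eps$;
\item[(iii)] $|\nabla(\rho,v)|\le C\eps^{2/5}$ outside the two strips $|y\mp t/M|\le C$, for all $t<T_\eps$.
\end{enumerate}
\end{theorem}

In a strip where the gradient blows up, the proof gives the usual geometric picture. The solution stays regular in coordinates adapted to a family of characteristic surfaces, and the Jacobian of these coordinates tends to zero linearly in time.

If $U^{in}$ does not depend on $x$, then $(\rho,v^y)$ solves the one-dimensional Euler system. Its nonzero, small, compactly supported solutions blow up by John's theorem \cite{John74}. This gives a complete alternative.

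\begin{corollary}
Let $M>0$ and $U^{in}\in C_c^\infty(\T\times\R)$. For all sufficiently small $\eps>0$, the solution of \eqref{euler}--\eqref{data} is globally smooth if and only if it is a stationary shear flow, that is, $U^{in}=(0,a(y),0)$.
\end{corollary}

\begin{remark}[Comparison with the incompressible case]
Take $U^{in}=(0,\nabla^\perp\phi)$, where $\phi\not\equiv0$ is compactly supported, depends on $x$, and has the Gevrey regularity required in \cite{BM}. For small $\eps$ the incompressible solution is global and converges to a shear flow. For any fixed $M>0$ and small $\eps$, the compressible solution forms a shock. It does so much earlier than the time $\eps^{-1}$ for which perturbations of a fluid at rest are guaranteed to stay smooth.
\end{remark}

\begin{remark}[Scope]
As in \cite{Hor,Al99,KWYY}, the profile is fixed before $\eps$ is sent to zero. The required smallness of $\eps$ depends on $U^{in}$ and $M$. We do not continue the solution past $T_\eps$.
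\end{remark}

\subsection{Before the shock}
The number $\tau_\pm$ is the lifespan of the solution of
\begin{equation}\label{burgers}
\pa_\tau f_\pm=\pm\frac\kappa M\tau^{3/2}f_\pm\pa_\theta f_\pm,\qquad f_\pm(0,\theta,r)=F_\pm(\theta,r).
\end{equation}
Throughout the paper, Sobolev norms are taken in the moving frame $(X,Y)=(x-ty,y)$. We denote by $q=(\rho+\omega)/(1+\rho)$ the perturbation of the potential vorticity, and by $f_{\neq}$ a function minus its $x$-average.

\begin{theorem}\label{before}
Let $U^{in}\in C_c^\infty$, $\tau'<\tau_*$ and $n\ge0$. For small $\eps$ we have $T_\eps>\tau'\eps^{-2/5}$. Uniformly for $0\le t\le\tau'\eps^{-2/5}$,
\begin{gather}
\big\lVert\tfrac12(\rho\pm Mv^y)-\eps\jap t^{1/2}f_\pm(\eps^{2/5}t,\theta_\pm,r_\pm)\big\rVert_{H^n}\le C\eps+o(\eps)\jap t^{1/2},\label{approx}\\
\norm{\pa_y\Delta^{-1}\omega_{\neq}}_{L^2}+\jap t\norm{\pa_x\Delta^{-1}\omega}_{L^2}\le C\eps\jap t^{-1/2}.\label{damp}
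\end{gather}
Moreover $\norm{q(t)-q(0)}_{H^n}=o(\eps)$ in the moving frame.
\end{theorem}

Since \eqref{burgers} conserves the $L^2$ norm, both the growth and the damping found in \cite{ADM} persist in the nonlinear problem for almost the whole lifespan.

\subsubsection*{Strategy of proof}
The sound waves have amplitude $\eps t^{1/2}$ and wavelength $t^{-1}$. The time integral of their gradient is therefore $\eps t^{5/2}$, which explains the exponent. To reach this time scale we cannot lose any power of $t$ in the energy estimates. We measure derivatives in the moving frame in the \emph{physical} $H^{-1/2}$ norm, which corresponds to the weights of \cite{ADM}. The linear symmetrizer can be chosen so close to the identity that it may be added to the quasilinear one. The potential vorticity is measured in a second, anisotropic, norm of order $-1/2$.

\subsection{The singularity}
Two more facts are needed for Theorem \ref{main}. The first is that $\tau_*<\infty$. The lower bound in \cite{ADM} holds outside an exceptional set of data. We show by a Paley--Wiener argument that every compactly supported datum depending on $x$ radiates. The second fact is that the Euler solution really breaks down when the Burgers solution does.

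\subsubsection*{Strategy of proof}
We pass to eikonal coordinates, as in \cite{Al99,Chr}. Energy estimates in these coordinates are local, whereas the energy that controls the shear is nonlocal. We therefore use the two on different time intervals.

We first construct an approximate solution of arbitrarily high order which is smooth in eikonal coordinates. The nonlocal energy loses only a fixed power of $\eps$, so the true solution follows the approximate one until a time $O(\eps^{2/5})$ before the Jacobian vanishes. This use of high-order approximations is in the spirit of \cite{Gre}. On the short remaining interval the shear is harmless. There we use Alinhac's good unknown \cite{Al89} and a weight of the kind introduced in \cite{Al01}. As in Christodoulou's work \cite{Chr}, the top-order energy degenerates at a rate independent of the number of derivatives, and integration in time then bounds the lower derivatives.

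\subsubsection*{Outline of the paper}
Section \ref{sec:lin} constructs the radiation fields and shows that they do not vanish. Theorem \ref{before} is proved in Section \ref{sec:before} and Theorem \ref{main} in Section \ref{sec:shock}.

\subsubsection*{Notations}
Multiplying $x,y,u$ by $M$ preserves the Couette flow. We may thus take $M=1$, with $\T$ a circle of arbitrary fixed length. We assume that $U^{in}$ is supported in $|y|\le R$, so the solution is supported in $|y|\le R+t$. We set
\[
\delta=\eps^{2/5},\qquad T=\delta^{-1},\qquad \tau=\delta t,\qquad\text{so that}\qquad \eps T^{1/2}=\delta^2 .
\]
Implicit constants may depend on the circle, $P$, $U^{in}$, the number of derivatives and an upper bound $\bar\tau$ for $\tau$, but not on $\eps$.

We write $f_0$ for the $x$-average, $\nabla=(\pa_x,\pa_y)$, $\pa=(\pa_X,\pa_Y)=(\pa_x,\pa_y+t\pa_x)$ and $D=\pa_t+y\pa_x$. The variables $(k,\eta)$ are dual to $(X,Y)$, and
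\[
\zeta=\eta-kt,\qquad \lambda=(k^2+\zeta^2)^{1/2},\qquad \cT_\pm f=f(X\pm g(t),Y\mp t).
\]
Let $v=(a,b)$, $v^\perp=(-b,a)$ and $U=(\rho,a,b)$. Define
\[
w_\pm[U]=\tfrac12(\rho\pm b),\qquad \Xi[U]=\rho+\pa_xb-\pa_ya,\qquad BU=(0,b,0).
\]
Let $A_1,A_2$ be the symmetric matrices with $A\cdot\nabla U=(\dv v,\nabla\rho)$. Then \eqref{euler} reads
\begin{equation}\label{eqU}
\cR(U):=DU+A\cdot\nabla\big(U+Q(U)\big)+BU-(0,\rho v^\perp)=-(0,\Xi[U]v^\perp),
\end{equation}
where $Q(U)=\big(\frac12|v|^2+\int_1^{1+\rho}s^{-1}P'(s)\,ds-\rho,\ \rho v\big)=O(|U|^2)$. The matrix $Q'(U)$ is symmetric, so $I+Q'(U)$ symmetrizes $\cR$. For every smooth $U$,
\begin{equation}\label{XiR}
\Xi[\cR(U)]=D\,\Xi[U].
\end{equation}
Hence solutions satisfy $D\Xi+\dv(\Xi v)=0$ and $Dq+v\cdot\nabla q=0$.

We also use $c=P'(1+\rho)^{1/2}$, $\sigma=\int_1^{1+\rho}s^{-1}P'(s)^{1/2}ds$ and $\cU=(\sigma,a,b)$. In these variables
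\begin{equation}\label{eqsym}
D\cU+v\cdot\nabla\cU+cA\cdot\nabla\cU+B\cU=0,\qquad c=1+(\kappa-1)\sigma+O(\sigma^2).
\end{equation}
In the moving frame this is a symmetric hyperbolic system with no explicit dependence on $(X,Y)$. We use the standard local theory \cite{Majda}. Smooth solutions exist locally, are unique in domains of determinacy, and continue as long as they remain small in $L^\infty$ and bounded in $W^{1,\infty}$.

\section{The radiation fields}\label{sec:lin}
In this section we study the linearized system
\begin{equation}\label{lin}
\cL_0U:=DU+A\cdot\nabla U+BU=0.
\end{equation}

\begin{proposition}\label{prop:rad}
There are Fourier multipliers $\cS_\pm(t)$, vanishing at $k=0$, such that $\cS_\pm(t)U(t)$ is constant for every solution of \eqref{lin}. For every vector field $V$ and all $t,n\ge0$,
\begin{equation}\label{Sest}
\big\lVert\jap t^{1/2}\cT_\pm\cS_\pm(t)V-w_\pm[V_{\neq}]\big\rVert_{H^n}\lesssim\jap t^{-1}\norm{V_{\neq}}_{H^{n+3}} .
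\end{equation}
The expansion \eqref{rad} holds with $F_\pm=\cS_\pm(0)U^{in}$.
\end{proposition}

\begin{proposition}\label{prop:nonzero}
If $U^{in}\in C_c^\infty$ and $F_+=F_-=0$, then $\pa_xU^{in}=0$.
\end{proposition}

A nonzero $F_\pm$ has zero mean in $\theta$, so $\pa_\theta F_\pm$ takes both signs. Thus $\tau_*<\infty$ whenever $\pa_xU^{in}\not\equiv0$.

\subsection{Analysis at a fixed frequency}
Fix $k\neq0$ and $\eta$, and omit the hats on Fourier transforms. Note that $\lambda\ge|k|\gtrsim1$. The system \eqref{lin} becomes
\begin{equation}\label{ode}
\dot\rho=-i(ka+\zeta b),\qquad \dot a=-b-ik\rho,\qquad \dot b=-i\zeta\rho,
\end{equation}
and $\Xi=\rho+ikb-i\zeta a$ is constant. Put $d=(ka+\zeta b)/\lambda$. Then
\begin{equation}\label{normU}
|U|^2=|\rho|^2+|d|^2+\lambda^{-2}|\Xi-\rho|^2,
\end{equation}
\[
\dot\rho=-i\lambda d,\qquad \dot d=\frac{\dot\lambda}{\lambda}d-i\lambda\rho+\frac{2ik^2}{\lambda^3}(\Xi-\rho).
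\]
We diagonalize the weighted system of \cite{ADM}. With $\varsigma=\operatorname{sgn}k$, set
\begin{equation}\label{defz}
y_\pm=\frac{\rho\mp\varsigma d}{2\lambda^{1/2}},\qquad z_\pm=y_\pm+\beta_\pm y_\mp,\qquad \beta_\pm=\pm\frac{i\varsigma\dot\lambda}{4(1+\lambda^2)} .
\end{equation}
We have $|\dot\lambda|\le|k|$ and $|\ddot\lambda|\le k^2/\lambda$. Hence $|\beta_\pm|\le1/8$, $|z|\approx|y|$ and $|\dot\beta_\pm|\lesssim k^2\lambda^{-3}$. A computation gives
\[
\dot y_\pm=\pm i\varsigma\lambda y_\pm-\frac{\dot\lambda}{2\lambda}y_\mp\mp i\varsigma k^2\lambda^{-7/2}(\Xi-\rho),\qquad \mp2i\varsigma\lambda\beta_\pm-\frac{\dot\lambda}{2\lambda}=-\frac{\dot\lambda}{2\lambda(1+\lambda^2)}.
\]
It follows that
\begin{equation}\label{zode}
|\dot z_\pm\mp i\varsigma\lambda z_\pm|\lesssim k^2\lambda^{-3}\big(|z|+\lambda^{-1/2}|\Xi|\big).
\end{equation}
Since $\int_\R k^2\lambda^{-2}dt=\pi$, Gr\"onwall's lemma yields
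\begin{equation}\label{zbd}
|z(t')|\lesssim|z(t)|+|k|^{-3/2}|\Xi|\qquad\text{for all }t,t'\in\R.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:rad}]
Suppose first that $t\ge\max\{1,2|\eta/k|\}$. Then $\lambda\approx|k|t$ and $\varsigma\lambda=k\jap t-\eta+O(|\eta|t^{-2})$. We integrate \eqref{zode} over $[t,\infty)$ and use $|\Xi|\lesssim\lambda(t)|U(t)|$. This shows that $e^{\mp i(kg-\eta t)}z_\pm$ has a limit, which we call $|k|^{-1/2}F_\pm$, and that
\[
\big|e^{\mp i(kg-\eta t)}z_\pm(t)-|k|^{-1/2}F_\pm\big|\lesssim\jap\eta t^{-1}\lambda^{-1/2}|U(t)|.
\]
Define $\cS_\pm(t)$ as the linear map $U(t)\mapsto F_\pm$. We have
\[
b+\varsigma d=O(t^{-1}|U|),\qquad \beta_\pm=O(t^{-1}),\qquad \lambda=|k|\jap t\big(1+O(|\eta|/t)\big).
\]
Therefore
\begin{equation}\label{pointS}
\big|\jap t^{1/2}e^{\pm i(kg-\eta t)}F_\pm-w_\pm[U(t)]\big|\lesssim\jap\eta^3\jap t^{-1}|U(t)|.
\end{equation}
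For the remaining $t\ge0$ we have $\jap t\lesssim\jap\eta$ and $\lambda\lesssim|k|\jap\eta$. Then \eqref{zbd} gives $|F_\pm|\lesssim\jap\eta|U(t)|$, so \eqref{pointS} still holds. This proves \eqref{Sest}.

By \eqref{normU} and \eqref{zbd}, the solution with datum $U^{in}$ obeys $\norm{U_{\neq}}_{H^n}\lesssim\jap t^{1/2}$. The averages $(\rho_0,b_0)$ solve the one-dimensional wave system and stay bounded. Hence \eqref{rad} follows from \eqref{Sest}.
\end{proof}

\subsection{Compactly supported data radiate}
\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
Suppose that $\widehat U^{in}(k,\cdot)\not\equiv0$ for some $k\neq0$. In the variable $s=t-\eta/k$ the system \eqref{ode} does not depend on $\eta$. Consider the space of its solutions with $z\to0$ as $s\to+\infty$. By \eqref{zbd} and \eqref{normU}, the functional $\Xi$ is injective on this space. By hypothesis the space is not trivial. It is therefore spanned by one solution $\Psi(s)$ with $\Xi=1$, and
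\[
\widehat U^{in}(k,\eta)=\widehat\Xi^{in}(k,\eta)\,\Psi(-\eta/k).
\]
The second component $\Psi_2$ is entire, since \eqref{ode} has polynomial coefficients. By compact support it is a quotient of two entire functions of exponential type. Lindel\"of's theorem states that such a quotient, if entire, has exponential type \cite[Chapter I]{Levin}. Thus $c_j=\Psi_2^{(j)}(0)$ satisfies $|c_j|\le C^{j+1}$.

From \eqref{ode} we get $\ddot a+\lambda^2a=i\zeta\Xi$, that is, $\Psi_2''+k^2(1+s^2)\Psi_2=-iks$. Equivalently,
\[
c_{j+2}+k^2c_j+k^2j(j-1)c_{j-2}=-ik\,\mathbf 1_{j=1}.
\]
The series $\mathcal J(\phi)=\sum_jc_j\phi^{(j)}(0)/j!$ defines a continuous functional on the space of entire functions. The recursion says that
\[
\mathcal J\big(k^2\phi''+(s^2+k^2)\phi\big)=-ik\,\phi'(0)
\]
for monomials $\phi$, and hence for all entire $\phi$. Choosing a solution of $k^2\phi''+(s^2+k^2)\phi=0$ with $\phi'(0)=1$ gives a contradiction.
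\end{proof}

\section{The dynamics before the shock}\label{sec:before}
All times in this section lie in $[0,\bar\tau T]$. Define the multipliers and norms
\[
\Lambda=(1+\lambda^2)^{1/2},\quad \Gamma=(1+k^2+\delta^2\eta^2)^{1/2},\quad \norm f_*=\norm{\Lambda^{-1/2}f}_{L^2},\quad \norm f_\flat=\norm{\Gamma^{-1/2}f}_{L^2}.
\]
We have $\Gamma\lesssim\Lambda\lesssim T\Gamma$, $\delta\jap{k,\eta}\le\Gamma\le\jap{k,\eta}$ and $\Lambda\lesssim\jap t\jap{k,\eta}$. Consequently
\begin{equation}\label{norms}
\begin{gathered}
\norm f_*+\norm f_{H^{-1/2}}\lesssim\norm f_\flat\lesssim T^{1/2}\min\{\norm f_*,\norm f_{H^{-1/2}}\},\\
\norm{\nabla f}_*\lesssim T^{1/2}\norm{\pa f}_{H^{-1/2}},\qquad \norm{\phi f}_\flat\lesssim\norm\phi_{W^{1,\infty}}\norm f_\flat .
\end{gathered}
\end{equation}
The product rule follows by interpolation and duality from the same rule for $\norm f_{L^2}$ and $\norm{\Gamma f}_{L^2}$.

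The low frequencies of $a_0$ may grow in $L^2$, so we treat them separately. Let $\ell$ be the part of $a$ with $k=0$ and $|\eta|\le1$. Put $\mathbf e=(0,1,0)$ and $\PP U=U-\ell\mathbf e$. If $a$ is supported in $|y|\lesssim T$, then
\begin{equation}\label{poinc}
\norm\ell_{L^2}\lesssim T\norm{\pa_ya_0}_{H^{-1}},\qquad \norm\ell_{W^{n,\infty}}\lesssim T^{1/2}\norm{\pa_ya_0}_{H^{-1}} .
\end{equation}
For the first bound, apply Poincar\'e's inequality to a mollification of $a_0$ at unit scale. The second follows from $\norm\ell_{L^\infty}^2\le2\norm\ell_{L^2}\norm{\pa_y\ell}_{L^2}$.

The vector fields $\pa_X$, $\pa_Y$ and $\pa_t$, the last taken at fixed $(x,y)$, commute with $D$ and $\nabla$. Let $Z^I$ range over the words in one of the two families $\{\pa_X,\pa_Y\}$ and $\{\pa_X,\pa_Y,\pa_t\}$. Define $|f|_m=\sum_{|I|\le m}\norm{Z^If}_{L^\infty}$ and
\[
\cE_n=\sum_{|I|\le n}\big(\norm{\PP Z^IU}_*+\norm{Z^Iq}_\flat\big),\qquad \Theta_m=T|U|_m+T^{3/2}|q|_m .
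\]
The key estimate is the following. Its second part is needed only in Section \ref{sec:shock}.

\begin{proposition}\label{prop:energy}
Let $n\ge12$ and $m=\lfloor n/2\rfloor+2$. Let $(U,q)$ be smooth on $[t_0,t]$ and supported in $|y|\lesssim T$, with $\Theta_m\le1$.

\textup{(a)} If $U$ solves \eqref{eqU} and $q=\Xi[U]/(1+\rho)$, then for either family
\begin{equation}\label{energy}
\cE_n(t)^2\lesssim\cE_n(t_0)^2+\int_{t_0}^t\Theta_m\cE_n^2\,dt',\qquad \Theta_{n-2}\lesssim T^{3/2}\cE_n .
\end{equation}

\textup{(b)} Let $t_0\gtrsim T$ and $\Upsilon=(1+\rho)q$. Suppose instead that
\[
\cR(U)=-(0,\Upsilon v^\perp)+G,\qquad Dq+v\cdot\nabla q=0,\qquad \Xi[U]=\Upsilon+\Xi',
\]
where $qG=0$, $\Xi'_0=0$ and
\begin{equation}\label{force}
T\norm{G_0}_{H^{n+1}}+\norm{G_{\neq}}_{H^{n+1}}+\norm{\Xi'}_{H^n}\lesssim\delta^3 .
\end{equation}
Then \eqref{energy} holds for the family $\{\pa_X,\pa_Y\}$, with $\delta(\cE_n^2+\eps^2)$ added to the integrand.
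\end{proposition}

We first deduce Theorem \ref{before}. The proposition is proved in Subsection \ref{sub:energy}.

\subsection{The Burgers approximation}
\begin{proof}[Proof of Theorem \ref{before}]
We use the family $\{\pa_X,\pa_Y\}$. Assume that $|U|_8\le K_0\delta^2$ on an interval $[0,t']$ with $t'\le\tau'T$ and $t'<T_\eps$. We shall improve this bound for large $K_0$ and small $\eps$. The symbols $\lesssim$, $O$ and $o$ may depend on $K_0$ but are uniform in $t'$.

\emph{Step 1: Sobolev bounds.} The transport equation gives $|q|_8\lesssim\eps$, so $\Theta_8\lesssim\delta$. By \eqref{energy} and induction on $n$, we get $\cE_n\lesssim\eps$ for each $n$. Since $\pa_ya_0=\rho_0-\Xi_0$, it follows that
\begin{equation}\label{basic}
\norm{U_{\neq}}_{H^n}\lesssim\eps\jap t^{1/2},\qquad \norm{(\rho_0,b_0,\pa_ya_0,q,\Xi)}_{H^n}\lesssim\eps .
\end{equation}
The identity $t\pa_Xa=\omega-\pa_Xb+\pa_Ya$ and the support property give
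\begin{equation}\label{abound}
\norm{a_{\neq}}_{H^n}\lesssim\eps\jap t^{-1/2},\qquad \norm{a_0}_{L^\infty}\le(2R+2t)^{1/2}\norm{\pa_ya_0}_{L^2}.
\end{equation}

\emph{Step 2: the averages.} Averaging \eqref{eqU} and using Step 1, we see that $\pa_t\rho_0+\pa_yb_0$, $\pa_tb_0+\pa_y\rho_0$ and $\pa_t\Xi_0$ are $O(\delta^4)$ in $H^n$. Since $T\delta^4=o(\eps)$, for small $\eps$ we obtain
\begin{equation}\label{zero}
\norm{(\rho_0,b_0,\pa_ya_0)}_{H^n}\le C_n\eps,\qquad\text{with $C_n$ independent of $K_0$ and $\tau'$.}
\end{equation}

\emph{Step 3: the profiles.} Write \eqref{eqsym} as $\cL_0\cU=\mathcal N$, and let $w_\pm=w_\pm[\cU]$. Since $\pa_y=\pa_Y-t\pa_X$, in each $H^n$ we have $\mathcal N=O(\eps^2\jap t^2)$ and
\[
w_\pm[\mathcal N]=\pm t\big(\kappa w_\pm+(\kappa-2)w_\mp\big)\pa_Xw_\pm+O(\eps^2\jap t).
\]
Set $G_\pm=\eps^{-1}\cS_\pm(t)\cU(t)$. Then $G_\pm(0)=F_\pm+O(\eps)$ and $\pa_tG_\pm=\eps^{-1}\cS_\pm(t)\mathcal N$. By \eqref{Sest} and \eqref{basic}, in each $H^n$,
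\begin{gather}
G_\pm=O(1),\qquad w_\pm=\eps\jap t^{1/2}\cT_\pm G_\pm+O(\eps),\label{wG}\\
\pa_\tau G_\pm=\pm\tau^{3/2}\Big[\big(\kappa G_\pm+(\kappa-2)\cT_\pm^{-1}\cT_\mp G_\mp\big)\pa_\theta G_\pm\Big]_{\neq}+O(\delta^{1/2}).\notag
\end{gather}
On $[0,\tau']$ the functions $f_\pm$ are bounded in each $H^n$ and have zero mean in $\theta$. Subtract \eqref{burgers}, multiply by $G_\pm-f_\pm$ and integrate by parts. Gr\"onwall's lemma gives
\[
\sum_\pm\norm{G_\pm-f_\pm}_{L^2}\lesssim\delta^{1/2}+\sum_\pm\int_0^{\tau'}\big\lVert(\cT_\pm^{-1}\cT_\mp f_\mp)\,\pa_\theta f_\pm\big\rVert_{L^2}\,d\tau .
\]
The operator $\cT_\pm^{-1}\cT_\mp$ translates $r$ by $\pm2\tau T$. The integral therefore tends to zero by dominated convergence. By interpolation $G_\pm-f_\pm=o(1)$ in each $H^n$, and \eqref{wG} gives \eqref{approx}.

\emph{Step 4: conclusion.} By \eqref{approx}, \eqref{abound} and \eqref{zero}, we have $|U|_8\le(C+o(1))\delta^2$ with $C$ independent of $K_0$. This closes the bootstrap, so $T_\eps>\tau'T$. The bound \eqref{damp} follows from \eqref{basic}, $\omega=\Xi-\rho$ and $|k|/\lambda\lesssim\jap\eta/\jap t$.

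Finally, $q$ is supported in $|y|\le R+1$ because $|b|\lesssim\delta^2$. On this set $\tau^{1/2}\cT_\pm f_\pm\to0$ in $C^n$, uniformly in $\tau\le\tau'$. Thus $b=o(\delta^2)$ there, and $Dq=o(\delta\eps)$ in $H^n$. Integration in time finishes the proof.
\end{proof}

\subsection{The weighted energy functional}\label{sub:energy}
We need one standard commutator estimate on $\T\times\R$:
\begin{equation}\label{comm}
\big\lVert[(1-\Delta)^{1/4},\phi]f\big\rVert_{H^{1/2}}\lesssim\norm\phi_{W^{1,\infty}}\norm f_{L^2}.
\end{equation}
Here the Laplacian and the norms refer to the same coordinates, which will be $(x,y)$, $(X,Y)$ or $(X,TY)$. To prove \eqref{comm}, split $\phi$ into the paraproduct $T_\phi$ and a remainder. The commutator with $T_\phi$ has order $-1/2$. The remainder maps $H^s$ to $H^{s+1}$ for $-1\le s\le0$. Both have norm $O(\norm\phi_{W^{1,\infty}})$; see \cite[Chapters 5 and 6]{Met}.

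\begin{lemma}\label{lem:key}
Let $\Sigma(t,x,y)$ be a real symmetric matrix with $\norm\Sigma_{L^\infty}$ smaller than a fixed constant. Suppose that $V=\PP V$ and
\begin{equation}\label{eqV}
DV+A\cdot\nabla\big((I+\Sigma)V\big)+\PP BV=\PP F.
\end{equation}
Then, with $\Theta=T\norm\Sigma_{W^{1,\infty}}+\norm{D\Sigma}_{L^\infty}$,
\[
\norm{V(t)}_*^2\lesssim\norm{V(t_0)}_*^2+\int_{t_0}^t\Big(\Theta\norm V_*^2+\norm F_*\norm V_*+\norm{\pa_x\Delta^{-1}\Xi[V]}_{L^2}^2\Big)dt'.
\]
\end{lemma}

\begin{proof}
At each frequency we define a Hermitian form $\mathcal H$ in $\widehat V=(\rho,a,b)$. With $z$ as in \eqref{defz}, let
\[
\mathcal H=\begin{cases}
2\exp\big(-C_1\int_0^tk^2\lambda^{-3}dt'\big)|z|^2+\lambda^{-3}|\Xi|^2,&k\neq0,\\
\Lambda^{-1}(|\rho|^2+|b|^2+\eta^{-2}|\Xi|^2),&k=0,\ |\eta|>1,\\
\Lambda^{-1}|\widehat V|^2,&k=0,\ |\eta|\le1.
\end{cases}
\]
For $k\neq0$ we have $\lambda\gtrsim\Gamma$, and hence
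\begin{equation}\label{intGamma}
\int_0^{\bar\tau T}k^2\lambda^{-2-j}\,dt\lesssim\Gamma^{-j},\qquad j\ge0 .
\end{equation}
By \eqref{normU}, \eqref{defz} and \eqref{intGamma}, we can write $\mathcal H=\Lambda^{-1}\jap{H\widehat V,\widehat V}$ with
\begin{equation}\label{Hprop}
H\approx I,\qquad |H-I|\lesssim\Gamma^{-1}\lesssim T\Lambda^{-1}.
\end{equation}
Consider the derivative of $\mathcal H$ along the flow of \eqref{eqV} with $\Sigma=0$ and $F=0$. It vanishes for $k=0$. For $k\neq0$ and $C_1$ large, \eqref{zode} gives
\begin{equation}\label{Hdot}
\dot{\mathcal H}\le Ck^2\lambda^{-4}|\Xi|^2 .
\end{equation}

In the general case, $\tilde V=\Lambda^{-1/2}V$ solves
\[
D\tilde V+A\cdot\nabla\big((I+\Sigma)\tilde V\big)+\tilde B\tilde V=\tilde F:=\Lambda^{-1/2}\PP F+A\cdot\nabla\Lambda^{-1/2}[\Lambda^{1/2},\Sigma]\tilde V,
\]
where $\tilde B=\PP B+\dot\Lambda/(2\Lambda)$ is bounded. By \eqref{comm} in the variables $(x,y)$, we have $\norm{\tilde F}_{L^2}\lesssim\norm F_*+\Theta\norm V_*$.

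We differentiate $\jap{(H+\Sigma)\tilde V,\tilde V}_{L^2}\approx\norm V_*^2$ in time. The terms containing neither $\Sigma$ nor $\tilde F$ are controlled by \eqref{Hdot}. Since $A\cdot\nabla$ is skew-adjoint, the terms containing both $\Sigma$ and $A\cdot\nabla$ add up to
\[
2\operatorname{Re}\jap{A\cdot\nabla(H-I)\tilde V,\Sigma\tilde V}_{L^2}.
\]
By \eqref{Hprop} this is $O(T\norm\Sigma_{L^\infty}\norm V_*^2)$. The remaining terms contain $D\Sigma$, $\Sigma\tilde B$ or $\tilde F$, and are bounded by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
We treat both parts at once, taking $G=0$ and $\Xi'=0$ in part (a). In each product we put the factor with the most derivatives in $\norm\cdot_\flat$ and the other factors in $W^{1,\infty}$. The total order never exceeds $n+1$, so the latter factors are controlled by $|\cdot|_m$.

\emph{Step 1: preliminary bounds.} By \eqref{norms} we have $\norm{Z^I(\rho,b)}_\flat\lesssim T^{1/2}\cE_n$ for $|I|\le n$. Since $\Theta_m\le1$, this gives $\norm{Z^I\Upsilon}_\flat\lesssim\cE_n$. Next, $\pa_ya_0=\rho_0-\Upsilon_0$, and in part (a) also $\pa_ta_0=-b_0+((\Upsilon-\rho)b)_0$. Hence
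\begin{equation}\label{ellbd}
\norm{Z^I\ell}_{H^1}\lesssim\cE_n,\qquad \norm{Z^IU}_\flat\lesssim T^{1/2}\cE_n\qquad\text{for }1\le|I|\le n .
\end{equation}
Together with \eqref{poinc} and the embedding $H^{3/2}\subset L^\infty$, this proves $\Theta_{n-2}\lesssim T^{3/2}\cE_n$.

\emph{Step 2: the acoustic part.} Let $1\le|I|\le n$, $\Sigma=Q'(U)$ and $N_I=Z^IQ(U)-\Sigma Z^IU$. Then $V=\PP Z^IU$ solves \eqref{eqV} with
\[
F=-A\cdot\nabla\big(N_I+(Z^I\ell)\Sigma\mathbf e\big)-Z^I\big(0,(\Upsilon-\rho)v^\perp\big)+Z^IG .
\]
For $|I|=0$ the same holds with $\Sigma=0$ and $N_I=Q(U)$. Every term of $\pa N_I$ is at least quadratic, and its highest derivative has order between $1$ and $n$. Thus \eqref{norms} and \eqref{ellbd} give
\[
\norm F_*\lesssim\Theta_m\cE_n+\norm{Z^IG}_* .
\]
In part (b) we have $\norm{Z^IG}_*\lesssim\delta^{7/2}=\delta\eps$, because $\Lambda^{-1}\lesssim\delta\jap\eta$ for $k\neq0$ and $t\gtrsim T$. The equation for $U$ gives $\Theta\lesssim\Theta_m+\norm G_{L^\infty}$.

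It remains to bound the last term in Lemma \ref{lem:key}. The contribution of $\Xi'$ to the integrand is $O(\delta^6)=O(\delta\eps^2)$. For $f=Z^I\Upsilon$ we use \eqref{intGamma} and the inequality $\sup_{t'}|\hat f|^2\le|\hat f(t_0)|^2+2\int|\hat f||\pa_t\hat f|\,dt'$. They give
\[
\int_{t_0}^t\norm{\pa_x\Delta^{-1}f}_{L^2}^2\,dt'\lesssim\norm{f(t_0)}_\flat^2+\int_{t_0}^t\norm f_\flat\norm{\Gamma^{-3/2}Df}_{L^2}\,dt' .
\]
Since $qG=0$, we have $D\Upsilon=-\dv(\Upsilon v)$. Therefore
\[
\norm{\Gamma^{-3/2}Df}_{L^2}\lesssim T\norm{Z^I(\Upsilon v)}_\flat\lesssim\Theta_m\cE_n .
\]

\emph{Step 3: the potential vorticity.} By \eqref{ellbd}, $\norm{[Z^I,v\cdot\nabla]q}_\flat\lesssim\Theta_m\cE_n$. In the coordinates $(X,TY)$ the multiplier $\Gamma$ is $(1-\Delta)^{1/2}$. The vector field $v\cdot\nabla$ has components $(a-tb,Tb)$ there, and their $W^{2,\infty}$ norm is $O(T|U|_2)$. Write the transport term as a divergence plus a term of order zero. Then \eqref{comm} and an integration by parts give
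\[
|\jap{\Gamma^{-1}f,v\cdot\nabla f}_{L^2}|\lesssim T|U|_2\norm f_\flat^2 .
\]
Hence $\frac d{dt}\norm{Z^Iq}_\flat^2\lesssim\Theta_m\cE_n^2$. Summing the estimates of Steps 2 and 3 over $I$ completes the proof.
\end{proof}

\section{The formation of the shock}\label{sec:shock}
From now on $\tau_*<\infty$. Fix $\bar\tau>\tau_*$ different from $\tau_\pm$. Fix also $L$ so large that
\begin{equation}\label{defL}
\tfrac25\bar\tau^{5/2}|\kappa\,\pa_\theta F_\pm|\le\tfrac18\qquad\text{for }|r|\ge L-10 .
\end{equation}
The symmetry $(x,y,u)\mapsto(-x,-y,-u)$ exchanges the two waves, so we describe only the upper one. We write $(\theta,r)=(\theta_+,r_+)$. Given a function $\psi(t,\xi,r)$, periodic in $\xi$, we define
\begin{equation}\label{defW}
\theta=\xi+\psi(t,\xi,r),\qquad J=1+\psi_\xi,\qquad W(t,\xi,r)=\delta^{-2}\cU(t,\xi+\psi,r).
\end{equation}

\begin{proposition}\label{prop:zone}
There is $\tau_1\in(0,\tau_*)$ such that the following holds for small $\eps$, with $t_1=\tau_1T$. In the zone $\{t_1\le t<\min(T_\eps,\bar\tau T),\ r\ge-L+4\}$ we have $q=0$, and there is a continuous function $\psi$ with these properties.
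\begin{enumerate}
\item[(a)] $J>0$, and $(W,\psi)$ is bounded in $C^{20}_{t,\xi,r}$ uniformly in $\eps$. Time derivatives may jump at one instant.
\item[(b)] $J\ge\frac12$ for $r\le-L+10$. Wherever $J\le\frac14$ we have $-\pa_tJ\approx\delta$ and $|W_\xi|\approx1$.
\end{enumerate}
Moreover, if $\tau_+<\bar\tau$ then $T_\eps\le(\tau_++o(1))T$.
\end{proposition}

We first show how the main theorem follows. The proposition is proved in Subsections \ref{sub:eik}--\ref{sub:last}.

\begin{proof}[Proof of Theorem \ref{main}]
The limit \eqref{life} follows from Proposition \ref{prop:nonzero}, Theorem \ref{before} and Proposition \ref{prop:zone} applied to both waves. To identify the first singularity we must control the region between the two zones.

\emph{Step 1: removing the waves.} Let $\chi$ be smooth, equal to $1$ on $(-\infty,-L+6]$ and to $0$ on $[-L+7,\infty)$. For $t_1\le t<T_\eps$ set
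\[
U^\circ=U_0+\chi(|y|-t)\,U_{\neq}.
\]
We claim that $(U^\circ,q)$ satisfies the equations of Proposition \ref{prop:energy}(b) and the bound \eqref{force}, with $n=12$. The errors $G$ and $\Xi'$ vanish for $|y|-t\le-L+6$. In the upper zone $\cR(U)=0$ and $\Xi[U]=0$, so $G=\cR(U^\circ)$ and $\Xi'=-\chi'(r)a_{\neq}$ there.

The average $G_0=(\cR(U^\circ)-\cR(U))_0$ contains no linear terms. It consists of averages of functions of $U$ and $U^\circ$ that vanish quadratically, and of their $r$-derivatives. Computing these averages with $d\theta=J\,d\xi$ and using (a), we find $G_0=O(\delta^4)$ in $C^{14}$.

The functions $G_{\neq}$ and $\Xi'$ are supported in $-L+6\le r\le-L+7$. There $J\ge\frac12$, so $U=O(\delta^2)$ in $C^{20}_{t,\theta,r}$. The nonlinear terms are thus $O(\delta^3)$, and $\cL_0U=O(\delta^3)$. The only unbounded part of $\cL_0$ in these coordinates is $t(I-A_2)\pa_\theta$. Hence $(I-A_2)U_{\neq}=O(\delta^3)$, and in particular $a_{\neq}=O(\delta^3)$. Since
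\[
\cL_0(\chi U_{\neq})=\chi\cL_0U_{\neq}-\chi'(I-A_2)U_{\neq},
\]
both $G_{\neq}$ and $\Xi'$ are $O(\delta^3)$ in $C^{14}$. The lower zone is identical. All the errors have support of bounded measure, so the claim follows.

\emph{Step 2: the interior stays regular.} Let $\tau_3\in(\tau_1,\tau_*)$, and let $\cE^\circ$ be the energy $\cE_{12}$ of $(U^\circ,q)$. By \eqref{defL}, the $H^{13}$ norms of $f_\pm(\tau_3)$ on $\{\pm r\le-L+7\}$ are bounded independently of $\tau_3$. Theorem \ref{before}, \eqref{abound} and \eqref{zero} therefore give $\cE^\circ(\tau_3T)\le C\eps$ for small $\eps$, with $C$ independent of $\tau_3$. As long as $\Theta_8\le1$, Proposition \ref{prop:energy}(b) yields
\[
\cE^\circ(t)^2\le C\eps^2+C\delta\int_{\tau_3T}^t\big(\eps^{-1}(\cE^\circ)^3+(\cE^\circ)^2+\eps^2\big)\,dt' .
\]
Recall that $\delta T_\eps\to\tau_*$. If $\tau_*-\tau_3$ is small, a continuity argument gives $\cE^\circ\lesssim\eps$ on $[\tau_3T,T_\eps)$. Hence $|U^\circ|_1\lesssim\delta^2$ and $|q|_0\lesssim\eps$ on this interval. With (a), Theorem \ref{before} and $\omega=(1+\rho)q-\rho$, this proves (i) and (iii).

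\emph{Step 3: the rate.} In the upper zone let $\mu(t)=\min J$. We have
\[
\pa_x\cU=\delta^2J^{-1}W_\xi,\qquad \pa_y\cU=\delta^2\big(W_r-(t+\psi_r)J^{-1}W_\xi\big).
\]
Thus $\sup|\nabla U|\lesssim\delta/\mu$ in the zone. By (b) the reverse inequality holds when $\mu\le\frac14$. Property (b) also gives $\mu\gtrsim\delta(T_\eps-t)$. By the continuation criterion, $\inf_{t<T_\eps}\mu=0$ in at least one of the two zones. In that zone (b) gives $\mu\approx\delta(T_\eps-t)$ near $T_\eps$. This proves (ii).
\end{proof}

\subsection{Eikonal coordinates}\label{sub:eik}
In the variables $(t,\theta,r)$, the system \eqref{eqsym} becomes
\begin{equation}\label{thetar}
\pa_t\cU+\mathsf P\pa_\theta\cU+\mathsf Q\pa_r\cU+B\cU=0,
\end{equation}
with $\mathsf P=\jap t+a-tb+c(A_1-tA_2)$ and $\mathsf Q=b-1+cA_2$. Put $s=t+\psi_r$. Then $\mathsf P-\psi_r\mathsf Q=\mathsf h+\mathsf A$, where
\[
\mathsf h=\jap t+\psi_r+a-sb-c\jap s,\qquad \mathsf A=c\big(\jap s+A_1-sA_2\big).
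\]
The symmetric matrix $\mathsf A$ has the orthogonal eigenvectors
\[
e_+(s)=\Big(1,\frac{-1}{\jap s},\frac s{\jap s}\Big),\qquad e_0(s)=\Big(0,\frac s{\jap s},\frac1{\jap s}\Big),\qquad e_-(s)=\Big(1,\frac1{\jap s},\frac{-s}{\jap s}\Big),
\]
with eigenvalues $0$, $c\jap s$ and $2c\jap s$. We require the surfaces $\xi=\mathrm{const}$ to be characteristic:
\begin{equation}\label{eik}
\psi_t=\mathsf h .
\end{equation}
Let $\cL=\pa_t+\mathsf Q\pa_r+B$, with derivatives now taken at fixed $\xi$. Where $J>0$, \eqref{thetar} is equivalent to $\cL W+J^{-1}\mathsf AW_\xi=0$, and hence to
\begin{equation}\label{geo}
e_+(s)\cdot\cL W=0,\qquad e_i(s)\cdot(J\cL W+\mathsf AW_\xi)=0\quad\text{for }i=0,- .
\end{equation}
The system \eqref{eik}--\eqref{geo} involves no division by $J$.

Regard $\mathsf h$ as a function of $t\approx T$ and of bounded arguments $W$ and $p=\psi_r$. Then
\begin{equation}\label{hbd}
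\text{$\mathsf h$ and all its derivatives are $O(\delta)$},\qquad\text{$\mathsf h_p$ and all its derivatives are $O(\delta^2)$}.
\end{equation}

\subsubsection*{Choice of $\tau_1$}
Apply Proposition \ref{prop:energy}(a) with the family $\{\pa_X,\pa_Y,\pa_t\}$. By compact support, $\cE_n(0)\lesssim\eps$. A continuity argument in \eqref{energy} gives $\tau_1\in(0,\tau_*/2)$ such that $\cE_{12}\lesssim\eps$ on $[0,2\tau_1T]$. By induction, $\cE_n\lesssim\eps$ on the same interval for each $n$.

The time derivative at fixed $(\theta,r)$ equals $\pa_t+\pa_Y+(r+t-\jap t)\pa_X$. It follows that $\delta^{-2}\cU$ is bounded in each $C^n_{t,\theta,r}$ for $t\in[t_1,t_1+1]$ and $r\ge-L-1$. By \eqref{hbd}, the method of characteristics solves \eqref{eik} with $\psi(t_1)=0$ on this time interval. The resulting pair $(W,\psi)$ is bounded in each $C^n$ on $[t_1,t_1+1]\times\T\times[-L,\infty)$.

\subsection{An approximate solution of arbitrary order}
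We work on $[t_1,\bar\tau T]\times\T\times[-L,\infty)$, with functions that vanish for $r\ge R+1$. The $C^n$ norms include time derivatives. In the next two displays, $O(\delta^j)$ denotes a smooth function of $t$, the unknowns and their first derivatives. It vanishes with the unknowns, and all its derivatives are $O(\delta^j)$ on bounded sets.

Write $W=we_+(t)+\alpha e_0(t)+ze_-(t)$. The quantities $e_i(s)-e_i(t)$, $e_i'(t)$ and $\mathsf Q-(A_2-I)$ are $O(\delta^2)$, and
\[
W=\Big(w+z,\ \alpha-\frac{w-z}t,\ w-z+\frac\alpha t\Big)+O(\delta^2).
\]
Multiply the last two equations of \eqref{geo} by $t/(c\jap s)=1+O(\delta)$. Then \eqref{eik}--\eqref{geo} become
\begin{equation}\label{scaled}
\begin{aligned}
\psi_t+\delta^2t\big(\kappa w+(\kappa-2)z\big)&=O(\delta^2),\\
2w_t+t^{-1}(\alpha_r-w+z)&=O(\delta^2),\\
t\alpha_\xi+J(\alpha_t-\alpha_r+w-z)&=O(\delta),\\
2tz_\xi+J(z_t-2z_r)&=O(\delta).
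\end{aligned}
\end{equation}
Denote the average in $\xi$ by a bar, and set
\[
\alpha=\bar\alpha+\delta^{1/2}\alpha',\qquad z=\bar z+\delta^{1/2}z',\qquad w'=w+\frac{\bar\alpha}{2t},\qquad \bW=(\alpha',z',\bar z,\psi,w',\bar\alpha).
\]
Split the last two equations of \eqref{scaled} into their averages and their oscillating parts. Add $t^{-1}$ times the average of the third equation to the second. Since $\bar J=1$, we obtain the equivalent system
\begin{equation}\label{tri}
\begin{aligned}
\pa_\xi(\alpha',z')&=\mathsf f_1,\\
(\pa_t-2\pa_r)\bar z&=\mathsf f_2,\\
\pa_t\psi+\delta^2t\big(\kappa w'+(\kappa-2)\bar z\big)&=\delta\mathsf f_3,\\
\pa_tw'-\tfrac1{2t}\big(w'-\overline{Jw'}\big)&=\delta\mathsf f_4,\\
(\pa_t-\pa_r)\bar\alpha+\overline{Jw'}-\bar z&=\mathsf f_5,
\end{aligned}
\qquad\qquad \mathsf f=\delta^{1/2}\mathcal F(\bW).
\end{equation}
Here $\mathsf f_1$ has zero average, and $\mathsf f_2,\mathsf f_5$ do not depend on $\xi$. The map $\mathcal F:C^{n+1}\to C^n$ is local in $(t,r)$. It is bounded and Lipschitz on bounded sets, uniformly in $\eps$.

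\begin{lemma}\label{lem:solve}
Prescribe $(\bar z,\psi,w',\bar\alpha)$ at $t=t_1$ to be the values of the true solution. For each given smooth $\mathsf f$ of the above form, \eqref{tri} has a unique solution $\bW=\mathcal G(\mathsf f)$. Its restriction to $[t_1,t]$ depends only on the restriction of $\mathsf f$. The map $\mathcal G:C^{n+1}\to C^n$ is bounded and Lipschitz on bounded sets, uniformly in $\eps$.
\end{lemma}

\begin{proof}
The first equation is solved by inverting $\pa_\xi$ on functions of zero average. The second and the fifth are transport equations. Their backward characteristics reach $t=t_1$ or $r=R+1$ in bounded time.

For the third and fourth equations put $\mathsf m=\overline{Jw'}$. Since $\overline{w'w'_\xi}=0$, they imply
\[
\pa_t\mathsf m=\delta\,\overline{w'\pa_\xi\mathsf f_3+\mathsf f_4-\psi\,\pa_\xi\mathsf f_4}.
\]
Treat $\mathsf m$ as an independent unknown. We then have a linear ODE for $(\psi,w',\mathsf m)$ in $C^n_{\xi,r}$, with coefficients $O(\delta)$ on an interval of length $O(T)$. For its solution, $\mathsf d=\overline{Jw'}-\mathsf m$ satisfies $\pa_t\mathsf d=\mathsf d/(2t)$ and $\mathsf d(t_1)=0$, so $\mathsf d=0$. Time derivatives are estimated from the equations.
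\end{proof}

Define $\bW^0=\mathcal G(0)$ and $\bW^{j+1}=\mathcal G(\delta^{1/2}\mathcal F(\bW^j))$. By induction on $j$, for all $n$,
\begin{equation}\label{iter}
\norm{\bW^{j+1}-\bW^j}_{C^n}\le C_{j,n}\delta^{(j+1)/2}.
\end{equation}
Let $(W^j,\psi^j)$ be the corresponding pair. For $\eps$ small, depending on $j$ and $n$, its $C^n$ norm is bounded \emph{independently of $j$}.

We call a quantity \emph{negligible} if, for any $n$ and $n'$, its $C^n$ norm is $O(\delta^{n'})$ once $j$ is large enough. By \eqref{iter}, $(W^j,\psi^j)$ solves \eqref{eik}--\eqref{geo} up to a negligible error. On $[t_1,t_1+1]$ the true solution is a fixed point of the iteration. It is bounded there in each $C^n$, because \eqref{scaled} gives $\pa_\xi(\alpha,z)=O(\delta)$. The same induction shows that it differs from $\bW^j$ by a negligible amount on that interval.

\subsubsection*{The approximate Jacobian}
By \eqref{approx} and \eqref{zero}, at $t=t_1$ we have $w'=\tau_1^{1/2}f_+(\tau_1,\xi,r)+o(1)$, $\mathsf m=o(1)$ and $\bar z=o(1)$ in each $C^n$. We solve \eqref{tri} explicitly for $\mathsf f=0$, and then use \eqref{iter}. With $\varphi=\kappa\,\pa_\theta f_+(\tau_1,\xi,r)$, the $j$-th iterate satisfies
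\begin{equation}\label{Japp}
\begin{gathered}
\kappa w_\xi=\tau^{1/2}\varphi+o(1),\qquad \pa_tJ=-\delta\big(\tau^{3/2}\varphi+o(1)\big),\\
J=1-\tfrac25\big(\tau^{5/2}-\tau_1^{5/2}\big)\varphi+o(1).
\end{gathered}
\end{equation}
The limit of $J$ is the Jacobian of the characteristic flow of \eqref{burgers} from $\tau_1$ to $\tau$. It first vanishes at $\tau=\tau_+$. By \eqref{defL} it is at least $7/9$ for $r\le-L+10$. Where $J\le\frac12$ we must have $\varphi\gtrsim1$. Hence $-\pa_tJ\approx\delta$ and $|W_\xi|\approx1$ there.

Let $\mu(t)=\min J\le1$. If $\tau_+<\bar\tau$, let $t_2$ be the first time at which $\mu=\delta^2$. Then $\delta t_2\to\tau_+$. If $\tau_+>\bar\tau$, let $t_2=\bar\tau T$. In both cases
\begin{equation}\label{logT}
\mu\ge\delta^2\ \text{ on }[t_1,t_2],\qquad \int_{t_1}^{t_2}\frac\delta\mu\,dt\le C\log T,
\end{equation}
with $C$ independent of $j$.

\subsection{Comparison with the true solution}
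On $[t_1,t_2]$ we invert \eqref{defW} for $(W^j,\psi^j)$ and pass from $\sigma$ to $\rho$. We then multiply by a cutoff in $r$ that vanishes near $r=-L$ and equals $1$ for $r\ge-L+1$. Call the result $\Ua$. Its support has bounded measure, and
\begin{equation}\label{Uabd}
\norm{\Ua}_{L^\infty}\lesssim\delta^2,\qquad T\norm{\Ua}_{W^{1,\infty}}+\norm{D\Ua}_{L^\infty}\lesssim\frac\delta\mu,\qquad \norm{\Ua}_{C^n}\le T^{C_n}.
\end{equation}
Here and in this subsection, constants do not depend on $j$.

\begin{lemma}\label{lem:shadow}
In the region $\{t_1\le t\le t_2,\ t<T_\eps,\ r\ge-L+3\}$ we have $q=0$, and $U-\Ua$ is negligible.
\end{lemma}

\begin{proof}
For $r\ge-L+1$, $\Ua$ solves \eqref{eqU} up to a negligible error. Its potential vorticity perturbation is negligible there at $t=t_1$, because $q(t_1)$ is supported in $|y|\le R+1$. Backward particle paths stay in $r\ge-L+1$. Hence $\Xi[\Ua]$ is smaller than any given power of $\delta$ in $L^\infty$ when $j$ is large. Interpolation with \eqref{Uabd} shows that it is negligible. Thus $\cR(\Ua)$ is negligible for $r\ge-L+1$.

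Let $\tilde\chi(r)$ vanish for $r\le-L+1$ and equal $1$ for $r\ge-L+2$. On all of $\T\times\R$ we solve the symmetrizable system
\[
\cR(\Ua+V)-\cR(\Ua)=G:=-\tilde\chi\,\cR(\Ua),\qquad V(t_1)=\tilde\chi\,(U-\Ua)(t_1).
\]
Fix $n\ge12$, and assume as a bootstrap hypothesis that $\norm V_{H^{n-1}}\le\delta^3$. Then $V$ is supported in $|y|\lesssim T$. By \eqref{XiR} we have $D\Xi[V]=\Xi[G]$. So $V(t_1)$, $G$ and $\Xi[V]$ are bounded in $H^n$ by a number $\mathfrak n$, which is an arbitrarily high power of $\delta$ for large $j$.

Let $E_i=\sum_{|I|\le i}\norm{\PP\pa^IV}_*$ and $V=\PP V+\ell\mathbf e$. By \eqref{poinc},
\begin{equation}\label{ellV}
\delta\norm\ell_{L^2}+\delta^{1/2}\norm\ell_{W^{1,\infty}}\lesssim E_0+\mathfrak n .
\end{equation}
Write the difference of the terms $(0,\rho v^\perp)$ for $\Ua+V$ and $\Ua$ as $\Sigma'V$, where $\Sigma'$ is linear in $(\Ua,V)$.

For $i=0$, the function $\PP V$ solves \eqref{eqV} with
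\[
\Sigma=\int_0^1Q'(\Ua+s'V)\,ds',\qquad F=-A\cdot\nabla(\ell\,\Sigma\mathbf e)+\Sigma'V+G .
\]
By \eqref{Uabd} and the equation for $V$ we have $\Theta\lesssim\delta/\mu$. Moreover $\Sigma$ and $\Sigma'$ are $O(\delta^2/\mu)$ in $W^{1,\infty}\cap H^1$. Hence \eqref{norms} and \eqref{ellV} give $\norm F_*\lesssim(\delta/\mu)(E_0+\mathfrak n)+\mathfrak n$.

For $1\le|I|=i\le n$, take $\Sigma=Q'(\Ua+V)$ and
\[
N_I=\pa^I\big(Q(\Ua+V)-Q(\Ua)\big)-\Sigma\pa^IV .
\]
Then $\PP\pa^IV$ solves \eqref{eqV} with $F=-A\cdot\nabla(N_I+(\pa^I\ell)\Sigma\mathbf e)+\pa^I(\Sigma'V+G)$. Both $\pa N_I$ and $\pa^I(\Sigma'V)$ are sums of terms $\phi\,\pa^{I'}V$ with $|I'|\le i$ and $\norm\phi_{W^{2,\infty}}\le T^{C_n}$. When $|I'|=i$ we also have $\norm\phi_{L^\infty}\lesssim\delta^2/\mu$. For these top-order terms we use
\[
\norm{\phi\,\pa f}_{H^{-1/2}}\lesssim\norm\phi_{L^\infty}\norm f_{H^{1/2}}+\norm\phi_{W^{2,\infty}}\norm f_{H^{-1/2}},
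\]
which follows from the adjoint of \eqref{comm}. With \eqref{norms} and \eqref{ellV} we obtain
\[
\norm F_*\le C_n\frac\delta\mu E_i+T^{C_n}(E_{i-1}+\mathfrak n).
\]

Lemma \ref{lem:key}, Gr\"onwall's lemma and \eqref{logT} now give $E_n\le T^{C_n}\mathfrak n$, by induction on $i$. For large $j$ this closes the bootstrap. Thus $V$ exists on $[t_1,t_2]$ and is negligible, its time derivatives being estimated from the equation.

For $r\ge-L+2$ we have $\cR(\Ua+V)=0$, and $\Ua+V=U$ at $t=t_1$. By \eqref{XiR}, $\Xi[\Ua+V]=0$ in this region, so $\Ua+V$ solves \eqref{eqU} there. Its characteristic speeds in $y$ are at most $1+O(\delta^2)$. By local uniqueness it coincides with $U$ for $r\ge-L+2+\delta^{3/2}(t-t_1)$ and $t<T_\eps$.
\end{proof}

Taking $\psi=\psi^j$ proves Proposition \ref{prop:zone} for $t\le t_2$. The proof is therefore complete unless $\tau_+<\bar\tau$ and $t_2<T_\eps$, which we now assume.

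\subsection{The collapse of the characteristics}\label{sub:last}
For $t\ge t_2$, let $\psi$ solve \eqref{eik} for the true solution, with $\psi(t_2)=\psi^j(t_2)$. We work on
\[
\mathcal D_t=\T\times[-L+3+(t-t_2),\,R+2],\qquad t\le t_2+1 .
\]
By \eqref{hbd}, no boundary condition is needed on the left. The pair $\Phi=(W,\psi)$ vanishes near $r=R+2$. In this subsection $\pa^I$ denotes derivatives in $(t,\xi,r)$, and $\mu(t)=\min_{\mathcal D_t}J$.

Let $N$ be a large even integer, to be chosen below. Constants $C,c_0$ do not depend on $N$, while $C_N$ may. At $t=t_2$, the equations express time derivatives of $\Phi$ through space derivatives and powers of $J^{-1}\le T^2$. By Lemma \ref{lem:shadow}, for $j$ large depending on $N$,
\begin{equation}\label{init}
\pa^I\Phi(t_2)=\pa^I(W^j,\psi^j)(t_2)+O(\delta^2),\qquad |I|\le N .
\end{equation}

\subsubsection*{The bootstrap}
Let $[t_2,t^*)$, with $t^*\le\min\{T_\eps,t_2+1\}$, be the maximal interval on which $\psi$ is smooth, $J>0$, and
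\begin{equation}\label{boot}
|\pa^I\Phi(t)-\pa^I\Phi(t_2)|\le\delta^{1/2}\quad\text{on }\mathcal D_t,\qquad |I|\le N/2+2 .
\end{equation}
The $C^2$ norm of $\Phi$ is then bounded independently of $N$. By \eqref{eik} and \eqref{hbd}, we have $J(t)=J(t_2)+O(\delta)$ and $\pa_tJ(t)=\pa_tJ(t_2)+O(\delta^{3/2})$. Hence \eqref{Japp} and \eqref{init} give property (b) of Proposition \ref{prop:zone} on $[t_2,t^*)$. Since $\mu(t_2)=\delta^2$, it follows that
\begin{equation}\label{mu}
\mu'\le-c_0\delta\ \text{ a.e.},\qquad t^*-t_2\le C\delta,\qquad \mu(t')\ge c_0\delta(t-t')\ \text{ for }t'\le t<t^* .
\end{equation}

\subsubsection*{The differentiated equations}
For $1\le|I|\le N$ define
\[
\psi_I=\pa^I\psi,\qquad W_I=\pa^IW-J^{-1}\psi_IW_\xi,\qquad S_i=1+\sum_{1\le|I'|\le i}|\pa^{I'}\Phi| .
\]
Each equation in \eqref{eik}--\eqref{geo} is a smooth relation between $t$, $\Phi$ and its first derivatives. Applying $\pa^I$ gives the linearized equation for $\pa^I\Phi$, plus a remainder that involves at most $|I|$ derivatives of $\Phi$. In each term of the remainder, all factors but one are bounded by \eqref{boot}. For \eqref{eik}, the bounds \eqref{hbd} give
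\begin{equation}\label{eqpsiI}
\pa_t\psi_I-\mathsf h_p\pa_r\psi_I=\mathsf h_W\cdot\pa^IW+R_\psi,\qquad |R_\psi|\le C_N(\delta S_{|I|-1}+\delta^2S_{|I|}).
\end{equation}
In \eqref{geo} the only large coefficients are $c\jap se_i(s)$, and all their derivatives are bounded. The three remainders are therefore at most $C_NS_{|I|}$.

The left side of \eqref{thetar}, divided by $\delta^2$ and written in the coordinates \eqref{defW}, is
\[
\big(\cL W+J^{-1}\mathsf AW_\xi\big)-J^{-1}(\psi_t-\mathsf h)W_\xi .
\]
We linearize this expression at our solution, in the direction $\pa^I\Phi$, in two ways. On the one hand, the induced variation of $\delta^{-2}\cU$ at fixed $\theta$ is $W_I$. Since the expression vanishes on the solution, the result is the linearization of \eqref{thetar} applied to $W_I$. This is Alinhac's identity \cite{Al89}. On the other hand, the equations \eqref{geo} are the products of the first bracket with $e_+$, $Je_0$ and $Je_-$. That bracket also vanishes on the solution, so its linearization is determined by the three remainders. Comparing the two computations gives
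\begin{equation}\label{eqWI}
J\cL W_I+\mathsf A\pa_\xi W_I=\mathsf CW_I+JR_++R_\perp-R_\psi W_\xi,
\end{equation}
where
\[
|\mathsf C|\le C\delta,\qquad |R_+|+|R_\perp|\le C_NS_{|I|},\qquad R_\perp\cdot e_+(s)=0 .
\]
The matrix $\mathsf C$ comes from the dependence of $\mathsf P$ and $\mathsf Q$ on $\cU$. Its bound uses $|\pa_\cU\mathsf P|\lesssim T$ and $J|\pa_{\theta,r}\cU|\lesssim\delta^2$.

\subsubsection*{The energy estimate}
Let $K\ge1$ and $0<\vartheta<1$. Set
\[
\mathfrak e=J+\sum_{1\le|I|\le N}\vartheta^{2|I|}\big(J|W_I|^2+J^{-1}\psi_I^2\big),\qquad \mathfrak E(t)=\int_{\mathcal D_t}e^{K\psi}\,\mathfrak e\,d\xi\,dr .
\]
By the definition of $W_I$,
\begin{equation}\label{Sbd}
J|\pa^I\Phi|^2\le C\big(J|W_I|^2+J^{-1}\psi_I^2\big),\qquad \vartheta^iS_i\le C_N(\mathfrak e/J)^{1/2}.
\end{equation}
Multiply \eqref{eqWI} by $2\vartheta^{2|I|}e^{K\psi}W_I$ and \eqref{eqpsiI} by $2\vartheta^{2|I|}e^{K\psi}J^{-1}\psi_I$. Then integrate by parts and sum over $I$. The left boundary moves with speed $1$, while $\mathsf Q\le C\delta^2$ and $|\mathsf h_p|\le C\delta^2$. The boundary terms therefore have a good sign. We bound the interior contributions to $\mathfrak E'$, omitting the factor $e^{K\psi}$.

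\emph{Derivatives of the coefficients.} Since $\mathsf A=\mathsf P-\psi_r\mathsf Q-\psi_t$, we have
\[
J_t+\pa_r(J\mathsf Q)+\pa_\xi\mathsf A=\pa_\xi\mathsf P-\psi_r\pa_\xi\mathsf Q+J\pa_r\mathsf Q=O(\delta).
\]
The quantities $\mathsf C$, $J_t$, $\mathsf h_W$, $\mathsf h_pJ_r$ and $\pa_r\mathsf h_p$ are also $O(\delta)$. By the first bound in \eqref{Sbd}, all these terms contribute at most $C(\delta/\mu)\mathfrak e$.

\emph{Derivatives of the weight.} Let $W_I^\perp$ be the part of $W_I$ orthogonal to $e_+(s)$. We have $\psi_\xi=J-1$, $|\mathsf A|\le CT$ and $\mathsf AW_I\cdot W_I\ge c_0T|W_I^\perp|^2$. The weight thus contributes at most
\[
CKT\,\mathfrak e-c_0KT\sum_I\vartheta^{2|I|}|W_I^\perp|^2 .
\]

\emph{Remainders.} The terms with $B$ and $JR_+$ contribute at most $C_N\mathfrak e$. By \eqref{eqpsiI} and \eqref{Sbd}, the two terms with $R_\psi$ contribute at most $C_N(\vartheta+\delta)(\delta/\mu)\mathfrak e$. Finally, $R_\perp$ pairs only with $W_I^\perp$, and
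\[
2\vartheta^{2|I|}|R_\perp||W_I^\perp|\le c_0KT\vartheta^{2|I|}|W_I^\perp|^2+\frac{C_N}K\,\frac\delta\mu\,\mathfrak e .
\]

Altogether,
\[
\mathfrak E'\le\Big[\big(C+C_N(K^{-1}+\vartheta+\delta)\big)\frac\delta\mu+C_NKT\Big]\mathfrak E .
\]
We fix $K$ large and $\vartheta$ small, depending on $N$, so that the coefficient of $\delta/\mu$ is at most $C+1$. By \eqref{mu}, we have $T(t^*-t_2)\le C$ and $\int_{t_2}^t\delta/\mu\,dt'\le c_0^{-1}\log(\delta^2/\mu(t))$. Also $\mathfrak E(t_2)\le C_N\delta^{-2}$ by \eqref{init}. Gr\"onwall's lemma and \eqref{Sbd} give an integer $N_0\ge2$, \emph{independent of $N$}, such that
\begin{equation}\label{top}
\norm{\pa^I\Phi(t)}_{L^2(\mathcal D_t)}\le C_N\delta^{-2}\Big(\frac{\delta^2}{\mu(t)}\Big)^{N_0},\qquad 1\le|I|\le N .
\end{equation}

\begin{proof}[End of the proof of Proposition \ref{prop:zone}]
Choose $N=2N_0+40$, then $j$ large, and then $\eps$ small. For $|I|\le N-N_0-1$, apply Taylor's formula in time to $\pa^I\Phi$, with remainder of order $N_0+1$. By \eqref{init}, \eqref{mu} and \eqref{top},
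\[
\norm{\pa^I\Phi(t)-\pa^I\Phi(t_2)}_{L^2(\mathcal D_t)}\le C_N\delta+C_N\delta^{-2}\int_{t_2}^t\Big(\frac{\delta^2(t-t')}{\mu(t')}\Big)^{N_0}dt'\le C_N\delta .
\]
Since $N/2+4\le N-N_0-1$, the Sobolev embedding improves the right side of \eqref{boot} to $C_N\delta$.

Suppose that $t^*<T_\eps$. Then $\cU$ is smooth near $t^*$. The function $\psi$ is bounded in $C^2$, so the method of characteristics continues it smoothly past $t^*$. Differentiating \eqref{eik} in $\xi$ gives
\[
J_t-\mathsf h_pJ_r=(\pa_\cU\mathsf h\cdot\pa_\theta\cU)\,J,
\]
a linear equation with bounded coefficients. Hence $J$ stays positive past $t^*$. Since $t^*\le t_2+C\delta<t_2+1$, this contradicts the maximality of $t^*$.

Therefore $T_\eps=t^*\le t_2+C\delta=(\tau_++o(1))T$. On $[t_2,T_\eps)$, property (a) follows from \eqref{boot}, and (b) was obtained above. Backward particle paths stay in $\mathcal D_t$ or reach the unperturbed region, so $q=0$ throughout the zone.
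\end{proof}

\end{document}
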